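\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Knull}{\operatorname{K}_0}
\newcommand{\Kuh}{\operatorname{K}_0^{\mathrm{uh}}}
\newcommand{\Var}[1]{\mathit{Var}_{#1}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aff}[1]{\mathbb{A}^{#1}}
\newcommand{\proj}[1]{\mathbb{P}^{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
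\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\begin{document}
\title[Inseparable resolution up to an abelian factor]{Inseparable
resolution up to an abelian factor and the universal Euler
characteristic in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the product of a supersingular and an ordinary elliptic
curve over an algebraically closed field of characteristic $p>0$. We
prove that for every irreducible projective variety $X$ some product
$X\times A^N$ has a smooth projective purely inseparable alteration,
on which a given proper closed subset of $X$ becomes a simple normal
crossings divisor. There is no restriction on $p$ or on the dimension.
This is a stable form of the conjecture of Abramovich and Oort. As a
consequence, smooth projective varieties generate the Grothendieck
ring of varieties modulo universal homeomorphisms once the class of
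$A$ is inverted.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. An
invariant of $k$-varieties which is additive for the decomposition
into a closed subset and its complement factors through the
Grothendieck ring $\Knull(\Var{k})$. In characteristic zero Bittner
showed in~\cite{Bittner} that this ring is generated by the smooth
projective varieties and that all relations come from blow-ups. The
statement about generators rests on resolution of singularities, the
one about relations on weak factorization. In characteristic $p$
neither tool is available, and one is often led to assume some form of
resolution, as Annala, Satriano and Sundbo do in~\cite{ASS}.

Following Nicaise and Sebag~\cite{NS}, we pass to the quotient
$\Kuh(\Var{k})$ in which the source and the target of a universal
homeomorphism have the same class. It would be generated by smooth
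projective varieties if every variety had a smooth \emph{purely
inseparable} alteration. That such alterations exist is a conjecture
of Abramovich and Oort~\cite[2.9]{AO}. Up to dimension three it
follows from resolution, see Cossart and Piltant~\cite{CP}. In all
dimensions Temkin proved in~\cite{Temkin1} that it holds locally along
each valuation. The global theorems of de Jong~\cite{dJ1,dJ2} give
either a smooth alteration, which in general has a separable part, or
a purely inseparable alteration with wild quotient singularities.
Gabber (see~\cite{IT}) and Temkin~\cite{Temkin2} control the primes
other than $p$ in the degree, but separable extensions of $p$-power
degree remain.

In this note we remove the separable part altogether, at the price of
a constant factor. Fix a supersingular elliptic curve $E_0$ and an
ordinary elliptic curve $E_1$ over $k$, and put $A=E_0\times E_1$. We
show that \emph{for every irreducible projective variety $X$ there is
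an $N$ such that $X\times A^N$ has a smooth projective purely
inseparable alteration}. Theorem~\ref{main} is the precise statement,
with a normal crossings boundary. It follows that every element of
$\Kuh(\Var{k})$, multiplied by a power of $[A]$, is an integral
combination of classes of smooth projective varieties. The same holds
over a base variety. We do not know how to cancel the factor $A^N$,
and we do not determine the relations between the generators.

The proof starts from a Galois alteration built out of stable curves,
as in the work of de Jong and of Abramovich and de Jong~\cite{AdJ}. We
mark the curves along the roots of an additive polynomial, a device
familiar from Belyi-type theorems such as Kedlaya's~\cite{Kedlaya}.
This forces the stabilizers to be constant along the boundary strata.
The two elliptic curves then absorb the wild ramification. The curve
$E_1$ has a nowhere vanishing logarithmic form. With it we make the
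ramification indices prime to $p$, much as Epp does in~\cite{Epp} for
discrete valuation rings. The curve $E_0$ has a nowhere vanishing
locally exact form. With it we split additive cocycles of the Galois
group on smooth families, which are torsors under abelian schemes of
the kind constructed by Moret-Bailly in~\cite{MB}. Once enough
cocycles are split, each local ring is free over its invariants under
wild inertia, and only toric singularities are left. For this last
point we rescale the group algebra by monomials, in the spirit of the
degenerations of $\Z/p$ to $\alpha_p$ of Tate and Oort~\cite{TO}, and
we blow up ideals similar to the torific ideals of~\cite{AdJ}.

\subsection*{Conventions:}
The field $k$ and the varieties $E_0$, $E_1$, $A$ are as above. A
\emph{variety} is a reduced separated scheme of finite type over $k$,
and its \emph{points} are its closed points. An \emph{alteration} is a
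generically finite surjective morphism of irreducible projective
varieties. It is \emph{purely inseparable} if the extension of
function fields is. We write $G_x$ for the stabilizer of a point $x$.

\section{Toroidal varieties and perfect descent}
\label{tools}
A \emph{toroidal variety} $(X,D)$ is a normal irreducible projective
variety with a reduced divisor which at every point is formally
isomorphic to a toric variety with the complement of its torus. The
\emph{branches} at a point $x$ are the components of $D$ in
$\Spec\hO_{X,x}$, and their reduced intersection is the \emph{stratum}
at $x$. We denote by $M_x$ the lattice of Cartier divisors on
$\Spec\hO_{X,x}$ which are supported on $D$. A nonzero ideal sheaf is
\emph{monomial} if at every point it is generated by equations of such
divisors. A \emph{toroidal modification} is a composition of
normalized blow-ups of monomial ideals. It is an isomorphism over
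$X-D$, and over $\hO_{X,x}$ it is pulled back from a toric
modification.

Let a finite group $G$ act faithfully on $(X,D)$. We call $(X,D)$
\emph{strict} if $X$ is smooth, $D$ has simple normal crossings, and
distinct components of $D$ which meet are never conjugate under $G$.
We recall two results. For the first see~\cite{KKMS},
\cite[\S5]{Niziol} and~\cite[VIII, 3.4]{IT}. The condition on
conjugate components is obtained by a final barycentric subdivision.

\begin{thm}
\label{toroidal}
A toroidal variety with an action of a finite group has an equivariant
toroidal modification which is strict, and on which finitely many
given monomial ideals become invertible.
\end{thm}

The second is contained in Theorem~4.1 of Bhatt and Scholze~\cite{BS}.

\begin{thm}
\label{descent}
Let $V\to U$ be a finite surjective morphism of affine $k$-schemes of
finite type. Then the \v{C}ech complex of perfect closures
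$$0\to\cO(U)_\perf\to\cO(V)_\perf\to\cO(V\times_UV)_\perf\to\cdots$$
is exact.
\end{thm}

\begin{defi}
We consider the following conditions on the action of $G$ on a
toroidal variety $(X,D)$.
\begin{itemize}
\item[(C)] For every $x$, the group $G_x$ preserves each branch at $x$
and acts trivially on the stratum at $x$.
\item[(U)] There are $G$-invariant units $u_1,\dots,u_m$ on $X-D$
whose divisors generate a subgroup of finite index in $M_x$ for every
$x$.
\item[(F)] For every $x$, the elements of $M_x$ which are divisors of
$G$-invariant rational functions form a subgroup of finite index prime
to $p$.
\end{itemize}
\end{defi}

\begin{rem}
\label{topological}
The three conditions pass to subgroups of $G$. Condition (C) only
involves reduced subschemes. It therefore passes to the product with a
smooth connected projective variety on which $G$ acts trivially, and
to toroidal varieties which map to such a product by an equivariant
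finite universal homeomorphism respecting the boundaries.
\end{rem}

\begin{lem}
\label{persist}
Each of \textup{(C)}, \textup{(U)}, \textup{(F)} is preserved by
equivariant toroidal modifications.
\end{lem}

\begin{proof}
Let $x'$ lie over $x$. The map $M_x\to M_{x'}$ is surjective, which
settles (U) and (F). Assume (C) and let $g\in G_{x'}$. Then $g$ acts
trivially on $M_x$, hence on $M_{x'}$, so it preserves each branch at
$x'$. The stratum at $x'$ is a germ of a torus over the stratum at
$x$. Its coordinates are equations $z$ of elements of
$\ker(M_x\to M_{x'})$. We have $gz=\epsilon z$ with $\epsilon$ a unit
at $x$. As $g$ has finite order and acts trivially on the stratum at
$x$, the restriction of $\epsilon$ to this stratum is a root of unity.
It equals $1$ because $g$ fixes $x'$ and $z(x')\neq0$.
\end{proof}

\section{The universal Euler characteristic in characteristic $p$}
\label{results}
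For a variety $S$ let $\Kuh(\Var{S})$ be the Grothendieck group of
$S$-varieties modulo the relations $[X]=[X']$ for universal
homeomorphisms $X'\to X$ over $S$. It is a module over the ring
$\Kuh(\Var{k})$.

\begin{thm}
\label{main}
Let $X$ be an irreducible projective variety and $Z\subsetneq X$ a
closed subset. There are an integer $N\ge0$, purely inseparable
alterations
$$\overline{X}\longrightarrow X\qquad\text{and}\qquad
f:Y\longrightarrow\overline{X}\times A^N,$$
and a dense open set $U\subset\overline{X}$ with the following
properties.
\begin{itemize}
\item[(a)] The variety $Y$ is smooth and projective over $k$.
\item[(b)] The map $f$ is a universal homeomorphism over
$U\times A^N$.
\item[(c)] The complement $D$ of $f^{-1}(U\times A^N)$ is a simple
normal crossings divisor, and the inverse image of $Z$ in $Y$ is a
union of components of $D$.
\end{itemize}
\end{thm}

\begin{cor}
\label{generate}
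Let $S$ be a quasi-projective variety and $\xi\in\Kuh(\Var{S})$. For
large $N$, the element $[A]^N\xi$ is an integral combination of
classes of $S$-varieties which are smooth over $k$ and projective over
$S$. In particular the ring $\Kuh(\Var{k})[[A]^{-1}]$ is generated by
$[A]^{-1}$ and the classes of smooth projective varieties.
\end{cor}

We begin by deriving the corollary from the theorem.

\begin{proof}[Proof of Corollary~\ref{generate}]
The subgroup generated by the classes in question is stable under
multiplication by $[A]$. We may assume that $\xi=[X^\circ]$ with
$X^\circ$ affine and irreducible, and that the claim holds in smaller
dimensions. Extend $X^\circ\to S$ to a morphism $X\to\overline{S}$ of
projective closures and apply Theorem~\ref{main} to $X$. Let $D^{(l)}$
be the disjoint union of the $l$-fold intersections of components of
$D$, with $D^{(0)}=Y$. Indicate the part lying over $S$ by a
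subscript. Then
$$[A]^N[U_S]=[(Y-D)_S]=\sum_l(-1)^l[D^{(l)}_S].$$
Since $\overline{X}\to X$ is a universal homeomorphism over a dense
open set, $[X^\circ]-[U_S]$ is a combination of classes of smaller
dimension.
\end{proof}

\begin{rem}
Thus a ring homomorphism out of $\Kuh(\Var{k})$ which sends $[A]$ to a
non-zero-divisor is determined by its values on smooth projective
varieties. The virtual Poincar\'e polynomial is an example. The curves
$E_0$ and $E_1$ may be chosen to suit the homomorphism.
\end{rem}

The remaining sections contain the proof of Theorem~\ref{main}.

\section{Galois covers of the projective line}
\label{curves}
Let $F$ be a finitely generated extension of $k$, and $C$ a smooth
connected projective curve over an algebraic closure $\overline{F}$.
Let $h:C\to\proj{1}$ be a Galois cover with group $\Gamma$. For a
finite set $V\subset\overline{F}$ containing $0$ and $1$ we put
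$\Sigma_V=h^{-1}(V\cup\{\infty\})$. Then $(C,\Sigma_V)$ is a stable
pointed curve. A point of a stable pointed curve is \emph{special} if
it is a node or a marked point.

\begin{prop}
\label{marking}
Let $V_0\subset\overline{F}$ be a finite set containing $0$, $1$ and
the finite branch points of $h$. There are a finite additive subgroup
$V\supset V_0$ of $\overline{F}$, stable under $\Aut(\overline{F}/F)$,
and a finite extension $F'/F$ over which $C$, $h$, $\Gamma$ and the
points of $\Sigma_V$ are defined, with the following property.

Let $\cO\supset k$ be a complete discrete valuation ring with
algebraically closed residue field whose fraction field contains $F'$.
Let $\cC$ be the stable model of $(C,\Sigma_V)$ over $\cO$ and $\cC_s$
its special fiber.
\begin{itemize}
\item[(a)] Let $\sigma$ be an automorphism of finite order of $\cC_s$
which normalizes the action of $\Gamma$ and preserves both the set of
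marked points and the subset of those above $\infty$. If $\sigma$
fixes a node, it preserves the two branches. If $\sigma$ fixes a
non-special point, it is the identity on the component containing that
point.
\item[(b)] Let $u=\prod_{v\in V}(h-v)$. At each node of $\cC_s$ there
is a branch on which a constant multiple of $u$ restricts to a nonzero
rational function with a pole at the node.
\end{itemize}
\end{prop}

We construct $V$ in the first step and then study its properties.

\setcounter{step}{0}
\begin{step}
\label{choiceV}
We can choose $V$ and $F'$ such that, for every $\cO$, each component
of the stable reduction of $(C,\Sigma_{V_0})$ has a non-special point
to which a point of $\Sigma_V$ specializes.
\end{step}

\begin{proof}
The moduli stack of stable pointed curves has a finite cover by a
projective scheme \cite[2.24]{dJ1}. So $(C,\Sigma_{V_0})$ extends to a
stable pointed curve $\cC^0$ over a projective variety $B_0$ whose
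function field is finite over $F$. For $b\in B_0$ choose an ample
effective Cartier divisor $H$ on $\cC^0$ which misses the special
points of the fiber over $b$. Then $H$ misses the special points of
all fibers over a neighborhood of $b$. Over this neighborhood $H$
contains no component of a fiber, so it is finite and flat, and it
meets every component of every fiber. Finitely many such neighborhoods
cover $B_0$.

Let $V$ be the group generated by $V_0$, by the values of $h$ on the
generic fibers of the corresponding divisors $H$, and by all their
conjugates over $F$. It is finite since the characteristic is $p$.
Take $F'$ so large that it contains $k(B_0)$, that all data are
defined over it, and that $(C,\Sigma_V)$ has a stable model over some
projective model of $F'$. The stable model of $(C,\Sigma_{V_0})$ over
$\cO$ is pulled back from one of our neighborhoods. By flatness every
point of the special fiber of $H$ is the specialization of a point of
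its generic fiber.
\end{proof}

\begin{step}
\label{deck}
Assertion (a) holds for the elements $\gamma$ of $\Gamma$.
\end{step}

\begin{proof}
Suppose that $\gamma$ fixes a non-special point but not its whole
component, or that it fixes a node and exchanges the branches. The
complete local ring of $\cC$ at this point is $\cO[[z]]$ or
$\cO[[z,z']]/(zz'-a)$. In both cases $\gamma z-z$ is a non-unit which
vanishes identically on no branch of the special fiber. So it has a
zero on the geometric generic fiber which specializes to our point.
The function $z$ separates the points with this specialization, hence
the zero is a fixed point of $\gamma$. It is then a ramification point
of $h$ and lies in $\Sigma_V$. But the points of $\Sigma_V$ specialize
to marked points.
\end{proof}

The quotient $\cP=\cC/\Gamma$ is a semistable model of $\proj{1}$, and
smooth points of $\cC_s$ map to smooth points of $\cP_s$
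\cite[Proposition 10.3.48]{Liu}. By Step~\ref{deck} nodes map to
nodes, and their two branches map to different branches. Thus $\cP_s$
is a tree of lines whose points are the $\Gamma$-orbits in $\cC_s$.
The points of $V\cup\{\infty\}$ specialize to distinct smooth points
of it, which we regard as marked. If a component $T$ of $\cC_s$ lies
over the component $T'$ of $\cP_s$, then $T$ is smooth, and the fibers
of $T\to T'$ are the orbits of its stabilizer $\Gamma_T$.

\begin{step}
\label{twopoints}
Every component $T'$ of $\cP_s$ has at least two special points.
\end{step}

\begin{proof}
Let $T$ lie over $T'$. Call a special point of $T$ \emph{new} if it is
marked by a point of $\Sigma_V-\Sigma_{V_0}$, or if it is a node at
which a tree of rational curves without points of $\Sigma_{V_0}$ is
attached to $T$. Call it \emph{old} otherwise. The group $\Gamma_T$
respects this distinction, so it suffices to find a point of each
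kind. There is an old one because $\cC_s$ is connected and
$\Sigma_{V_0}\neq\emptyset$. If $T$ survives when we forget
$\Sigma_V-\Sigma_{V_0}$ and stabilize, Step~\ref{choiceV} provides a
new one. Otherwise $T$ is rational with at most two old points, while
it has at least three special points.
\end{proof}

\begin{step}
Assertions (a) and (b) hold.
\end{step}

\begin{proof}
On a component $T'$ of $\cP_s$ let $\infty_{T'}$ be the special point
in the direction of the marked point $\infty$, and let $W$ be the set
of the other special points. By Step~\ref{twopoints} the set $W$ is
not empty, and each subtree attached at a point of $W$ contains the
specialization of a point of $V$. Hence $T'$ has a coordinate
$(h-v)/a$ with $v\in V$, whose pole is $\infty_{T'}$, and in this
coordinate $W$ is the reduction of the group $a^{-1}V\cap\cO$. In
particular $|W|$ is a power of $p$. Moreover a constant multiple of
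$u$ restricts to a nonconstant polynomial in this coordinate. Every
node of $\cP_s$ is of the form $\infty_{T'}$, so (b) follows.

An automorphism $\sigma$ as in (a) induces a homeomorphism of the tree
$\cP_s$ which fixes $\infty$. So it cannot exchange the branches at a
node. Suppose it fixes a non-special point $c\in T$. The map
$T/\Gamma_T\to T'$ is bijective, so $T/\Gamma_T\cong\proj{1}$. On this
line $\sigma$ fixes $\infty_{T'}$ and the image of $c$. It therefore
generates a cyclic group of order prime to $p$ which acts freely on
the remaining points, and in particular on $W$. This group must be
trivial. So $\sigma$ agrees on $T$ with an element of $\Gamma_T$, and
Step~\ref{deck} applies.
\end{proof}

This proves Proposition~\ref{marking}. \qed

\section{Alterations with constant inertia}
\label{tower}
Put $F_n=k(t_1,\dots,t_n)$.

\begin{prop}
\label{alteration}
Let $X$ be an irreducible projective variety whose function field $L$
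is finite over $F_n$, and let $X^\circ\subset X$ be a dense open set.
There are a finite normal extension $L'\supset L$ of $F_n$ and a
toroidal variety $(X',D)$ with function field $L'$ such that
\begin{itemize}
\item[(a)] $G=\Aut(L'/F_n)$ acts on $(X',D)$, the pair is strict, and
\textup{(C)} and \textup{(U)} hold,
\item[(b)] $X'\dashrightarrow X$ is a morphism which maps $X'-D$ into
$X^\circ$.
\end{itemize}
\end{prop}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. We may
assume that $L$ is normal over $F_n$. Embed $X$ in a projective space
such that no coordinate vanishes identically on $X$ and the locus
where none of them vanishes lies in $X^\circ$. Let $f_1,\dots,f_s$ be
the ratios of the coordinates. It suffices to find an equivariant
toroidal model of some $L'$ which satisfies (C) and (U) and on which
the $f_i$ are units outside the boundary. Indeed, the base ideal of
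the map to $X$ is then monomial, and we conclude by
Theorem~\ref{toroidal} and Lemma~\ref{persist}.

Let $F=F_{n-1}$. The compositum $L\overline{F}$ is the function field
of a smooth projective curve $C$ over $\overline{F}$. It is normal
over $\overline{F}(t_n)$, hence Galois over $\overline{F}(h)$, where
$h$ is a $p$-power root of $t_n$. Apply Proposition~\ref{marking} with
$V_0$ so large that $\Sigma_{V_0}$ contains the zeros and poles of the
$f_i$. After enlarging $F'$, the function field of $C$ over $F'$ is
$LF'$, and $(C,\Sigma_V)$ has a stable model over a projective model
$B_0$ of $F'$. Let $B_0^\circ$ be a dense open set over which this
model is smooth, and over which $u$ and the $f_i$ are units away from
the marked sections.

The induction hypothesis for $(B_0,B_0^\circ)$ gives a normal
extension $F''$ of $F$ with a model $(B,D_B)$. Let $X'\to B$ be the
pull-back of the stable model, and let $D$ be the union of the marked
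sections and the inverse image of $D_B$. At a node $x$ over $b\in B$
we have $\hO_{X',x}=\hO_{B,b}[[z,z']]/(zz'-a)$, where the divisor of
$a$ is supported on $D_B$. Hence $(X',D)$ is toroidal. Its function
field $L'=LF''$ is normal over $F_n$. The group $G$ acts on $B$ and on
the generic fiber. It normalizes $\Gamma$, fixes $h$ and $u$, and
preserves $\Sigma_V$. Since a stable model over a normal base is
determined by its generic fiber, $G$ acts on $(X',D)$.

We check (C). Let $g$ fix a point $x$ over $b$. Then $g$ preserves the
branches of $D_B$ and acts trivially on the stratum at $b$. Choose a
ring $\cO$ as in Proposition~\ref{marking} which contains and
dominates $\cO_{B,b}$. Part (a) of that proposition applies to the
action of $g$ on the fiber $X'_b$. It shows that $g$ preserves each
branch of $D$ at $x$. If $x$ is special, its stratum maps
isomorphically to the stratum at $b$ and we are done. Otherwise $g$ is
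the identity on the component of $X'_b$ through $x$. All nodes of
$X'_b$ persist over the stratum at $b$, so this component with its
special points extends to a smooth stable pointed curve over the
stratum. Such a curve has no infinitesimal automorphisms. Hence $g$ is
the identity on the whole family, and so on the stratum at $x$.

For (U) we take the invariant units of $B$ together with $u$. At a
non-special point $M_x=M_b$. At a special point $M_x/M_b\cong\Z$, and
we need that the class of $u$ in this group is not zero. This is clear
at a marked point. At a node it follows from
Proposition~\ref{marking}(b) by pulling back to $\cO$.
\end{proof}

\section{The ordinary curve}
\label{ordinary}

\begin{prop}
\label{roots}
Let $(X,D)$ be strict with an action of $G$ satisfying \textup{(C)}
and \textup{(U)}. There is an equivariant finite universal
homeomorphism $X^+\to X\times E_1^m$, where $G$ acts trivially on
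$E_1$, such that $X^+$ with the inverse image of $D$ is toroidal and
satisfies \textup{(C)} and \textup{(F)}.
\end{prop}

\begin{proof}
Let $u_1,\dots,u_m$ be as in (U). Only finitely many indices occur
there. Let $q>1$ be a power of $p$ divisible by their $p$-parts. Since
$E_1$ is ordinary, it has a divisor $\Theta$ whose class has order
exactly $q$. Let $\phi$ be a function with divisor $q\Theta$. It is
not a $p$-th power, so the regular form $d\phi/\phi$ is nonzero and
therefore vanishes nowhere. Denote by $\phi_j$ the function $\phi$ on
the $j$-th factor of $E_1^m$. We let $X^+$ be the normalization of
$X\times E_1^m$ in the field obtained by adjoining
$$(u_1\phi_1)^{1/q},\ \dots,\ (u_m\phi_m)^{1/q}.$$
The action of $G$ lifts and fixes these roots.

Fix a point of $X\times E_1^m$. Dividing $\phi_j$ by the $q$-th power
of a function on $E_1$, we may assume that it is a unit there. Choose
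\'etale coordinates $z_1,\dots,z_n$ on $X$ such that $z_1,\dots,z_r$
define the branches, and write $u_j=\epsilon_jz^{a_j}$ with
$\epsilon_j$ a unit and $a_j\in\Z^r$. As $d\phi_j\neq0$, the functions
$z_i$ and $v_j=\epsilon_j\phi_j$ define an \'etale map to
$\aff{n}\times\mathbb{G}_m^m$. Locally $X^+$ is thus the pull-back of
the normal toric cover defined by the $q$-th roots of the monomials
$z^{a_j}v_j$. So $X^+$ is toroidal, and its lattice at the point in
question is $\Z^r+\sum_j\Z\,a_j/q$. The divisors of the invariant
functions $(u_j\phi_j)^{1/q}$ generate $\sum_j\Z\,a_j/q$, which has
index prime to $p$ by the choice of $q$. This is (F). For (C) see
Remark~\ref{topological}.
\end{proof}

\section{The supersingular curve}
\label{supersingular}
In this section $W$ is an irreducible projective variety with an
action of a finite group $G$. For $g\in G$ let $J_g\subset\cO_W$ be
the ideal of the \emph{reduced} fixed locus of $g$.

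\begin{defi}
An irreducible projective $G$-variety $Y$ with an equivariant map to
$W$ is \emph{admissible} if each $g\in G$ induces the identity on the
closed subscheme defined by $J_g\cO_Y$. For a point $y$ of such a
variety, a cocycle $c:G_y\to\hO_{Y,y}$ (so that
$c_{gg'}=c_g+gc_{g'}$) is \emph{admissible} if $c_g\in J_g\hO_{Y,y}$
for all $g$.
\end{defi}

\begin{rem}
The variety $W$ is admissible. A point of an admissible variety has
the same stabilizer as its image in $W$. Coboundaries are admissible,
and so is the $p$-th power $(c_g^p)_g$ of an admissible cocycle.
\end{rem}

\begin{prop}
\label{split}
Let $Y$ be admissible. There are an admissible variety $Y'$, smooth
over $Y$, and an equivariant finite universal homeomorphism
$Y'\to Y\times E_0^m$ over $Y$ with the following property. If
$y'\in Y'$ lies over $y\in Y$, then every admissible cocycle
$G_y\to\hO_{Y,y}$ becomes a coboundary in $\hO_{Y',y'}$.
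\end{prop}

Let $\pi:Y\to Q=Y/G$ be the quotient map. Let $\cZ$ be the coherent
sheaf on $Q$ of cocycles $c:G\to\pi_*\cO_Y$ with
$c_g\in\pi_*(J_g\cO_Y)$ for all $g$.

\setcounter{step}{0}
\begin{step}
\label{shapiro}
Every admissible cocycle $G_y\to\hO_{Y,y}$ comes, up to a coboundary,
from an element of $\cZ\otimes\hO_{Q,\pi(y)}$.
\end{step}

\begin{proof}
The completion of $\pi_*\cO_Y$ at $\pi(y)$ is
$\prod_{\tilde y\in Gy}\hO_{Y,\tilde y}$. By Shapiro's lemma,
restriction to $G_y$ followed by projection to $\hO_{Y,y}$ is an
isomorphism on $H^1$. So let $c$ be a cocycle of $G$ with values in
the product whose image is admissible. We must show that the component
of $c_g$ at $\gamma y$ lies in the ideal generated by $J_g$. This is
vacuous unless $g=\gamma g_0\gamma^{-1}$ with $g_0\in G_y$. In that
case it follows from $c_g=\gamma c_{g_0}-(g-1)c_\gamma$.
\end{proof}

\begin{step}
\label{nilpotent}
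There is an integer $e$ such that $c^{p^e}$ is a coboundary for every
$y$ and every admissible cocycle $c:G_y\to\hO_{Y,y}$.
\end{step}

\begin{proof}
By Step~\ref{shapiro} and coherence, it suffices to find such an
exponent for a single section $c$ of $\cZ$ over an affine open set
$U\subset Q$. Let $V=\pi^{-1}U$, and consider the finite surjective
map
$$G\times V\to V\times_UV,\qquad(g,y)\mapsto(g^{-1}y,y).$$
If $\gamma$ fixes $y$, then $c_\gamma(y)=0$, hence
$c_{\gamma g}(y)=c_g(y)$. So the function $(g,y)\mapsto c_g(y)$ is
constant on the fibers. By Theorem~\ref{descent} it descends to an
element of $\cO(V\times_UV)_\perf$. The cocycle identity for $c$,
checked on points, says that this element is a \v{C}ech cocycle for
$V\to U$. Applying Theorem~\ref{descent} again, we find
$a\in\cO(V)_\perf$ with $c_g=ga-a$ for all $g$. Some $p^e$-th power of
$a$ lies in $\cO(V)$.
\end{proof}

\begin{step}
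\label{heightone}
There is a variety $Y'$ as in the proposition which splits those
admissible cocycles whose $p$-th power is a coboundary.
\end{step}

\begin{proof}
Let $\cF$ be the sheaf on $Q$ of pairs $(c,a)$ with $c\in\cZ$,
$a\in\pi_*\cO_Y$ and
$$ga-a=c_g^p\quad\text{for all }g\in G.$$
We make it an $\cO_Q$-module by $\psi\cdot(c,a)=(\psi c,\psi^pa)$.
Since Frobenius is finite, $\cF$ is the kernel of a map of coherent
sheaves, and its formation commutes with completion. By
Step~\ref{shapiro} and Shapiro's lemma, the cocycles we have to split
come from the completions of $\cF$. Choose a line bundle $\cL$ on $Q$,
generated by sections $s_1,\dots,s_m$, such that $\cF\otimes\cL$ is
generated by global sections. It suffices to split one such section
locally, since we can then take the fiber product over $Y$ of the
varieties obtained for a finite set of generators.

So we are given a cocycle $c_g\in H^0(Y,J_g\pi^*\cL)$ and a section
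$a\in H^0(Y,\pi^*\cL^p)$ with $ga-a=c_g^p$. Let $\eta$ be a nonzero
regular form on $E_0$. It vanishes nowhere. As $E_0$ is supersingular,
$\eta$ is killed by the Cartier operator, so Zariski locally
$\eta=d\phi$. Two such primitives satisfy $\phi'=\phi+b^p$ for a
unique regular function $b$. An index $i$ will refer to the $i$-th
factor of $E_0^m$. We define $Y'$ locally over $Y\times E_0^m$ by the
equation
$$w^p=a+\sum_{i=1}^m s_i^p\phi_i$$
in the total space of the pull-back of $\cL$, and we glue by
$w'=w+\sum s_ib_i$. The rule $gw=w+c_g$ respects the equation and the
gluing, and defines an action of $G$.

The map $Y'\to Y\times E_0^m$ is a finite universal homeomorphism.
Relative to $Y$, the differential of the equation is
$\sum s_i^p\eta_i$, which vanishes nowhere. So $Y'$ is smooth over
$Y$, and in particular it is an irreducible projective variety. It is
admissible because $c_g\in J_g\pi^*\cL$. Finally $c$ is locally the
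coboundary of $w$.
\end{proof}

Now apply Step~\ref{heightone} $e$ times in succession. If $c$ is an
admissible cocycle on $Y$, then $c^{p^{e-i}}$ is a coboundary after
$i$ applications. This proves Proposition~\ref{split}. \qed

\section{The quotient}
\label{quotient}

\begin{prop}
\label{tame}
Let $(W,D)$ be strict with an action of $G$ satisfying \textup{(C)}
and \textup{(F)}. There are an equivariant toroidal modification
$\widetilde{W}\to W$ and an equivariant finite universal homeomorphism
$\widetilde{Y}\to\widetilde{W}\times E_0^m$ such that
$\widetilde{Y}/G$ is toroidal, its boundary being the inverse image of
$D/G$.
\end{prop}

We first show that this implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
After blowing up $Z$ we may assume that it is the support of an
effective Cartier divisor. Choose a transcendence basis of $k(X)$ and
apply Proposition~\ref{alteration} with $X^\circ=X-Z$. Call the result
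$(X',D')$ and replace $G$ by its subgroup $\Aut(L'/k(X))$. Then
$\overline{X}=X'/G$ is a purely inseparable alteration of $X$. Put
$U=(X'-D')/G$.

Apply Proposition~\ref{roots} to $X'$, pass to a strict toroidal
modification $W$, and apply Proposition~\ref{tame}. Let $Y$ be a
smooth toroidal modification of $\widetilde{Y}/G$ with simple normal
crossings boundary. All the modifications are isomorphisms outside the
boundary. So we get a map $Y\to\overline{X}\times E_1^a\times E_0^b$
which is a universal homeomorphism over $U\times E_1^a\times E_0^b$,
and the boundary of $Y$ is the inverse image of $\overline{X}-U$. The
inverse image of $Z$ is a divisor contained in this boundary.
Multiplying $Y$ by copies of $E_0$ or $E_1$ we achieve $a=b$.
\end{proof}

It remains to prove Proposition~\ref{tame}. We keep the terminology of
Section~\ref{supersingular} and put $e=|G|$. For a point $x\in W$ we
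write $R=\hO_{W,x}$ and $I=G_x$.

\setcounter{step}{0}
\begin{step}
\label{local}
The branches at $x$ have equations $z_1,\dots,z_r\in R$ which are
eigenvectors of $I$. The subgroup $P$ fixing all of them is a
$p$-group, and $I=P\rtimes T$ with $T$ abelian of order prime to $p$.
Moreover:
\begin{itemize}
\item[(i)] For $g\in I-\{1\}$ the ideal $J_gR$ is nonzero and is
generated by nonconstant monomials in the $z_i$.
\item[(ii)] If $g=\sigma t$ with $\sigma\in P$ and $t\in T$, then
$J_\sigma R\subset J_gR$.
\item[(iii)] If $B$ is the complete local ring of an admissible
variety at a point over $x$, then $B=B^T[z_1,\dots,z_r]$.
\end{itemize}
\end{step}

\begin{proof}
By (F) there is an integer $b$ prime to $p$ such that $b$ times each
branch has an invariant equation. Its $b$-th root in $R$ is an
eigenvector. By (C) the elements of $P$ act unipotently on the
cotangent space at $x$. As automorphisms of order prime to $p$ are
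linearizable, $P$ is a $p$-group. The quotient $I/P$ embeds in
$(k^*)^r$, and the Schur--Zassenhaus theorem gives a complement $T$.

By (C) the fixed locus of $g$ is, near $x$, a union of intersections
of branches. This gives (i). The subgroup $I'\subset I$ which fixes
such an intersection pointwise is normal in $I$, so
$I'=(I'\cap P)(I'\cap T)$. Thus $\sigma t\in I'$ implies
$\sigma\in I'$, which gives (ii). In (iii), admissibility and (i) show
that $T$ acts trivially on $B/(z_1,\dots,z_r)$. Hence
$B=B^T+\sum z_iB$. Since $B$ is finite over the local ring
$B^T[z_1,\dots,z_r]$, Nakayama's lemma applies.
\end{proof}

From now on a \emph{monomial} is a monomial in $z_1,\dots,z_r$.
Monomials are fixed by $P$, and each of them has a character under
$T$. All characters of $T$ occur, and $z_i^e$ is invariant.

\begin{step}
\label{blowup}
There is a blow-up $W^\flat\to W$ of a $G$-stable monomial ideal such
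that $W^\flat$ is admissible and the following holds. In the complete
local ring $R^\flat$ of $W^\flat$ at a point over $x$, the monomials
with a given character and with all exponents at most $e^2$ are
totally ordered by divisibility.
\end{step}

\begin{proof}
Let $\Delta$, $\Delta'$ be $G$-invariant effective divisors supported
on $D$ with multiplicities at most $e^2+e$. Put
$\mathfrak{a}=\cO(-\Delta)+\cO(-\Delta')$, and let $\mathfrak{b}$ be
the ideal generated by the $G$-invariant local sections of
$\mathfrak{a}$. Then $\mathfrak{b}R$ is generated by
$(\mathfrak{a}R)^I$. By Step~\ref{local}(iii) the larger set
$(\mathfrak{a}R)^T$ is spanned over $R^T$ by the invariant monomials
in $\mathfrak{a}R$. So these monomials generate $\mathfrak{b}R$.

Let $W^\flat$ be the blow-up of the product of all the ideals
$\mathfrak{b}$. We do not normalize it. Over $R$ it is covered by the
spectra of rings generated over $R$ by $I$-invariant Laurent
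monomials. Hence it is admissible.

Given two monomials as in the statement, multiply both by the same
monomial, with exponents less than $e$, so that they become invariant.
As $(W,D)$ is strict, they are now local equations of two of the
divisors $\Delta$, $\Delta'$, and they generate the corresponding
ideal $\mathfrak{b}R$. This ideal is invertible in the local ring
$R^\flat$, so one of them divides the other.
\end{proof}

Fix such a ring $R^\flat$. Let $\Lambda$ be the $k$-span of the
Laurent monomials which lie in $R^\flat$. A \emph{letter} is a pair
$l=(\sigma,\chi)$, where $\sigma\in P-\{1\}$ and $\chi$ is a character
of $T$. Put
$$j_l=\frac{1}{|T|}\sum_{t\in T}\chi(t)^{-1}\,t(\sigma-1)t^{-1}\in
k[P].$$
Then $tj_lt^{-1}=\chi(t)j_l$ and
$\sum_\chi j_{(\sigma,\chi)}=\sigma-1$. Consider the monomials of
character $\chi$ in $J_\sigma R$. As this ideal is radical, each of
them is a multiple of one whose exponents are at most $e$. By
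Step~\ref{blowup} one of the latter divides all the others in
$R^\flat$. We denote it by $\pi_l$.

\begin{step}
\label{operators}
Let $B$ be the complete local ring of an admissible variety over
$W^\flat$, at a point over the chosen point of $W^\flat$. Then
$j_lB\subset\pi_lB$ for every letter $l=(\sigma,\chi)$.
\end{step}

\begin{proof}
The ideal $J_\sigma B$ is $T$-stable and contains $(\sigma-1)B$, so it
contains $j_lB$. By Step~\ref{local}(iii) it is spanned over $B^T$ by
the monomials in $J_\sigma R$. Its $\chi$-eigenspace therefore lies in
$\pi_lB$. This eigenspace contains $j_lB^T$. Now use that $j_l$
commutes with monomials and that $B=B^T[z_1,\dots,z_r]$.
\end{proof}

For a word $\omega=l_1\cdots l_s$, possibly empty, put
$j_\omega=j_{l_1}\cdots j_{l_s}$ and
$\pi_\omega=\pi_{l_1}\cdots\pi_{l_s}$. These two elements have the
same character. Let
$$h_\omega=\pi_\omega^{-1}j_\omega\in
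k[z_1^{\pm1},\dots,z_r^{\pm1}][P],\qquad
\cH=\sum_\omega\Lambda h_\omega .$$
We let $P$ act on this group algebra by left multiplication. We let
$T$ act on the coefficients through their characters and on $P$ by
conjugation. This defines a semilinear action of $I$, and $T$ fixes
every $h_\omega$. Note that $1\in\cH$.

\begin{step}
\label{basis}
The $\Lambda$-module $\cH$ has a basis $h_1,\dots,h_{|P|}$, consisting
of elements $h_\omega$, such that for all $g\in I$
$$g\cdot h_i-h_i\in\sum_{i'<i}(\Lambda\cap J_gR^\flat)\,h_{i'}.$$
\end{step}

\begin{proof}
The $|P|$-th power of the augmentation ideal of $k[P]$ is zero. So
$j_\omega=0$ unless $\omega$ has length less than $|P|$, and then the
exponents of $\pi_\omega$ are at most $e^2$. The $j_\omega$ span
$k[P]$. For each character, list the words of length less than $|P|$
with this character in such a way that each $\pi_\omega$ divides the
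preceding ones. Keep those words for which $j_\omega$ is not in the
span of its predecessors. The kept $j_\omega$ form a basis of $k[P]$.
Any $j_\omega$ is a $k$-linear combination of kept $j_{\omega'}$ with
$\pi_\omega\mid\pi_{\omega'}$. Hence the kept $h_\omega$ form a basis
of $\cH$.

Let $\omega$ be kept and let $l=(\sigma,\chi)$ be a letter. Applying
the last observation to the word $l\omega$, we see that $j_lh_\omega$
is a $k$-linear combination of elements
$(\pi_{\omega'}/\pi_\omega)h_{\omega'}$ with $\omega'$ kept and
$$\pi_{\omega'}/\pi_\omega\in\pi_l\Lambda\subset
\Lambda\cap J_\sigma R^\flat.$$
The condition that $\pi_{\omega'}/\pi_\omega$ lie in the maximal ideal
of $R^\flat$ defines a strict partial order on the kept words. Number
them so that $\omega'$ precedes $\omega$ whenever it holds. Summing
over $\chi$ gives the claim for $g=\sigma\in P$. The general case
follows from Step~\ref{local}(ii), as $T$ fixes the $h_i$.
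\end{proof}

Starting from $Y_0=W^\flat$, we apply Proposition~\ref{split} $e$
times. This gives smooth maps of admissible varieties
$$Y_e\longrightarrow\dots\longrightarrow Y_1\longrightarrow Y_0$$
and a finite universal homeomorphism $Y_e\to W^\flat\times E_0^m$. Let
$B$ be the complete local ring of $Y_e$ at a point over the chosen
point of $W^\flat$. By Step~\ref{operators} the $h_i$ act on $B$.

\begin{step}
\label{matrix}
There are $b_1,\dots,b_{|P|}\in B$ such that the matrix
$(h_ib_\nu)_{i,\nu}$ is triangular with ones on the diagonal.
\end{step}

\begin{proof}
Let $\cH_i$ be the span of $h_1,\dots,h_i$. It is $I$-stable. Let
$B_s$ be the complete local ring of $Y_s$ at the image of our point.
Fix $\nu$. By Step~\ref{basis}, the $\Lambda$-linear map
$\lambda:\cH_\nu\to B_0$ with $\lambda(h_\nu)=1$ and $\lambda(h_i)=0$
for $i<\nu$ is $I$-equivariant.

Suppose that it has been extended to an equivariant linear map
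$\lambda:\cH_{i-1}\to B_s$. By Step~\ref{basis},
$$c_g=\lambda(g\cdot h_i-h_i)$$
is an admissible cocycle. So $c_g=gb-b$ for some $b\in B_{s+1}$, and
setting $\lambda(h_i)=b$ gives an equivariant extension
$\cH_i\to B_{s+1}$. After fewer than $e$ such steps we obtain
$\lambda:\cH\to B$. Put $b_\nu=\lambda(1)$. For every word we have
$\pi_\omega\lambda(h_\omega)=\lambda(j_\omega\cdot1)=j_\omega b_\nu$.
Hence $h_ib_\nu=\lambda(h_i)$.
\end{proof}

Let $\widetilde{W}$ be a strict equivariant toroidal modification of
$W$ which dominates $W^\flat$, and put
$\widetilde{Y}=Y_e\times_{W^\flat}\widetilde{W}$. This variety is
smooth over $\widetilde{W}$, and it maps to
$\widetilde{W}\times E_0^m$ by a finite universal homeomorphism. So it
is smooth, its boundary has simple normal crossings, and it satisfies
(C) by Lemma~\ref{persist} and Remark~\ref{topological}.

\begin{step}
The quotient $\widetilde{Y}/G$ is toroidal.
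\end{step}

\begin{proof}
Let $\widetilde{B}$ be the complete local ring of $\widetilde{Y}$ at a
point $\tilde y$, and use the above notation for the images of
$\tilde y$ in $Y_e$, $W^\flat$ and $W$. Over $R$, the modification
$\widetilde{W}$ is pulled back from a toric modification along
$(z_1,\dots,z_r)$. Hence $\widetilde{B}$ is topologically generated by
the image of $B$ and by Laurent monomials, and the branches at
$\tilde y$ are defined by Laurent monomials $z'_1,\dots,z'_{r'}$.
Since $P$ fixes all Laurent monomials, it fixes $\tilde y$. Thus
$G_{\tilde y}=P\rtimes T'$ for a subgroup $T'\subset T$. The operators
$j_l$ are continuous and commute with Laurent monomials, so
Step~\ref{operators} gives
$j_l\widetilde{B}\subset\pi_l\widetilde{B}$. Therefore the $h_i$
preserve $\widetilde{B}$.

Let $K$ be the fraction field of $\widetilde{B}$. It has degree $|P|$
over $K^P$, and the $h_i$ are $K^P$-linear. By Step~\ref{matrix} the
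$b_\nu$ form a basis of $K$ over $K^P$. Write an element
$b\in\widetilde{B}$ as $\sum a_\nu b_\nu$ with $a_\nu\in K^P$. Then
$$\sum_\nu a_\nu\,(h_ib_\nu)=h_ib\in\widetilde{B}\qquad
\text{for all }i,$$
so all $a_\nu$ lie in $\widetilde{B}$. We conclude that
$\widetilde{B}$ is a free module over $\widetilde{B}^P$. As regularity
descends along faithfully flat maps, $\widetilde{B}^P$ is regular.

The $z'_i$ lie in $\widetilde{B}^P$. They are independent in the
cotangent space of $\widetilde{B}$, hence in that of
$\widetilde{B}^P$. By (C) the group $T'$ acts trivially on
$\widetilde{B}/(z')$, and so on its subring $\widetilde{B}^P/(z')$.
Since $|T'|$ is prime to $p$, we can complete the $z'_i$ to a regular
system of parameters of $\widetilde{B}^P$ by $T'$-invariant elements
$y_1,\dots,y_s$. The complete local ring of $\widetilde{Y}/G$ at the
image of $\tilde y$ is then
$$k[[z'_1,\dots,z'_{r'}]]^{T'}[[y_1,\dots,y_s]],$$
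where $T'$ acts diagonally. This is the complete local ring of a toric
variety, and the image of $z'_1\cdots z'_{r'}=0$ is the toric
boundary.
\end{proof}

This completes the proof of Proposition~\ref{tame}, and with it that
of Theorem~\ref{main}. \qed

\end{document}
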